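\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\Q{\mathbf Q}
\newcommand\Z{\mathbf Z}
\newcommand\K{\mathbf K}
\newcommand\F{\mathbf F}
\newcommand\E{\mathbf E}
\renewcommand\P{\mathbf P}
\newcommand\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Inverse Littlewood-Offord theorems for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{inverse Littlewood-Offord problem, concentration probability, generalized arithmetic progression, Schmidt rank}

\begin{abstract}
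Let $f$ be a polynomial of fixed degree $d$ in $n$ independent random signs, and put $\rho(f):=\sup_z\P(f=z)$. For $d=1$, the inverse theorems of Tao-Vu and Nguyen-Vu describe $f$ when $\rho(f)\ge n^{-C}$. We give such a description in every degree. Once $n^\eps$ variables are fixed, $f-z$ lies in the ideal generated by boundedly many integer polynomials with coefficients of size $n^{O(1)}$, and these vanish together with probability at least $(1-o(1))\rho(f)$.

We then determine two thresholds. If $\rho(f)\ge n^{-(r+1)d/2+\eps}$, then almost all coefficients of $f$ lie in a generalized arithmetic progression of rank $r$, after a form of Schmidt rank $O_{d,r}(1)$ is subtracted. If $\rho(f)\ge n^{-1+\eps}$ and $d=2$ or $d\ge4$, then $f$ is close to a reducible polynomial. For $d=3$ the same holds when $\rho(f)\ge n^{-0.92}$. This proves Costello's conjecture for quadratic polynomials and two conjectures of Jin, Kwan, Sauermann and Wang.
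\end{abstract}

\maketitle

\section{Introduction}

\subsection{The forward problem for polynomials}

Let $\K$ be $\R$ or $\C$, and let $f\in\K[x_1,\dots,x_n]$ have degree at most $d$. With $x$ uniform on $\{-1,1\}^n$, the \emph{concentration probability} of $f$ is
$$\rho(f):=\sup_z\P(f(x)=z).$$
For linear forms with non-zero coefficients, Erd\H os \cite{E45}, sharpening Littlewood and Offord \cite{LO}, proved $\rho(f)=O(n^{-1/2})$. The quadratic case became important through the work of Costello, Tao and Vu \cite{CTV} on random symmetric matrices. After the papers \cite{Cos,MNV,KS}, the bound $O(n^{-1/2})$ is now known in every degree for polynomials with $\Omega(n^d)$ non-zero coefficients; see \cite{Gre}. It is attained by $(x_1+\dots+x_n)^d$.

One expects a much better bound when $f$ does not factor. Call $f$ and $g$ \emph{$\eps$-close} if $f-g$ has at most $\eps n^d$ non-zero coefficients. Call a polynomial of degree at most $d$ \emph{reducible} if it is zero or a product of two non-constant polynomials over $\K$. Costello \cite{Cos} conjectured that $\rho(f)\le n^{-d/2+\eps}$ unless $f$ is close to a reducible polynomial. Kwan, Sah and Sawhney \cite[Appendix B]{JKSW} disproved this for $d\ge3$. They showed that
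\begin{equation}\label{eq:KSS}
L_1\cdots L_d-L_{d+1}\cdots L_{2d},
\end{equation}
where the $L_i$ are sums over disjoint equal blocks of variables, is far from reducible and has $\rho\gg1/n$. The quadratic case remained open.

Jin, Kwan, Sauermann and Wang proposed two replacements. The \emph{Schmidt rank} of a form is the least number of products of two forms of positive degree that add up to it.

\begin{conjecture}[{\cite[Conjecture 1.7]{JKSW}}]\label{conj:red}
For $d\ge2$ there is $c>1/2$ such that, for every $\eps>0$ and large $n$, either $\rho(f)\le n^{-c+\eps}$ or $f$ is $\eps$-close to a reducible polynomial.
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture 1.14]{JKSW}}]\label{conj:rank}
For $d\ge2$ there is $R$ such that, for every $\eps>0$ and large $n$, either $\rho(f)\le n^{-d/2+\eps}$ or $f$ is $\eps$-close to a form of Schmidt rank at most $R$.
\end{conjecture}

They suggested that $c=1$ should be admissible, which for $d=2$ is Costello's conjecture. They proved this for $d$-multilinear forms (the bilinear case is in \cite{Cos}), and they obtained $c=13/24$ for complex quadratics. Grebennikov and Kwan \cite{GK} obtained $c=1$ for $d\ne3$ when $f$ is a complex polynomial in boundedly many linear forms. For general polynomials of degree $d\ge3$, no $c>1/2$ was known. Conjecture \ref{conj:rank} was open even for $d=2$, where \cite{JKSW} proves it with $R$ depending on $\eps$.

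\subsection{The inverse problem}

A \emph{symmetric generalized arithmetic progression} (GAP) of \emph{rank} $r$ is a set $Q=\{\sum_{i\le r}m_ig_i: m_i\in\Z,\ |m_i|\le M_i\}$, and its \emph{volume} is $\prod(2M_i+1)$. Tao and Vu \cite{TV} found that GAPs explain all polynomially large concentration probabilities of linear forms. Nguyen and Vu gave the optimal statement.

\begin{theorem}[\cite{NV}]\label{thm:NV}
Let $C,\eps>0$, and let $f$ be a linear form with $\rho(f)\ge n^{-C}$. Then all but $\eps n$ coefficients of $f$ lie in a symmetric GAP of rank $r=O_{C,\eps}(1)$ and volume $O_{C,\eps}(\rho(f)^{-1}n^{-r/2})$.
\end{theorem}

In higher degree there are two sources of concentration.

\begin{example}\label{ex:GAP}
Let $f$ be multilinear, with coefficients in a symmetric GAP of rank $r$ and volume $N$. Chebyshev's inequality and the pigeonhole principle give $\rho(f)\gg n^{-rd/2}/N$.
\end{example}

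\begin{example}\label{ex:ideal}
Let $u_1,\dots,u_R$ be boundedly many integer polynomials with coefficients $n^{O(1)}$. After adjusting their constant terms, they vanish together with probability $n^{-O(1)}$. Hence $\rho(\sum u_lv_l)\ge n^{-O(1)}$, whatever the polynomials $v_l$ are.
\end{example}

The closest earlier inverse result is due to Nguyen \cite{Ng} and concerns $d=2$. It works row by row: most rows of the matrix of $f$, after correction by boundedly many fixed rows, have a large linear concentration probability. The progression obtained in this way may depend on the row. For $d\ge3$ no inverse theorem covering both examples was available; see the discussion in \cite{JKSW}.

\section{New results}

Our first theorem says that Example \ref{ex:ideal} is the only source of polynomial concentration, and that it accounts for the whole probability.

\begin{theorem}[Inverse theorem for polynomials]\label{thm:inverse}
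Given $d\ge1$, $C>0$ and $0<\eps<1$, there is $R$ such that the following holds for large $n$. Suppose that $\deg f\le d$ and $\rho:=\P(f=z)\ge n^{-C}$. Then one can fix at most $n^\eps$ variables so that, on the resulting subcube,
$$f-z=\sum_{l=1}^{R'}u_lv_l\qquad\text{and}\qquad\P(u_1=\dots=u_{R'}=0)\ge(1-1/n)\rho .$$
Here $R'\le R$, the $u_l$ have integer coefficients of size at most $n^R$, the $v_l$ have coefficients in $\K$, and $\deg u_l+\deg v_l\le d$.
\end{theorem}

The terms with $\deg u_l=d$ have their coefficients in a GAP. The next theorem bounds its rank, with the exponent of Example \ref{ex:GAP}.

\begin{theorem}[Rank of the progression]\label{thm:rank}
Given $d\ge2$ and $r\ge0$, there is $R$ with the following property. For every $\eps>0$ there is $c>0$ such that, if $n$ is large, $\deg f\le d$ and
$$\rho(f)\ge n^{-(r+1)d/2+\eps},$$
then all but $n^{d-c}$ coefficients of $f-h$ lie in $Q$, for some form $h$ of degree $d$ and Schmidt rank at most $R$ and some symmetric GAP $Q$ of rank at most $r$ and volume at most $n^R$.
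\end{theorem}

For $r=0$ we have $Q=\{0\}$, and $R$ does not depend on $\eps$.

\begin{corollary}
Conjecture \ref{conj:rank} holds over $\R$ and over $\C$.
\end{corollary}

Our last theorem settles Conjecture \ref{conj:red}. Put $c_d:=1$ for $d\ne3$ and $c_3:=3/2-1/\sqrt3=0.922\ldots$.

\begin{theorem}[Reducibility]\label{thm:red}
Let $d\ge2$, $\eps>0$ and $\K\in\{\R,\C\}$. If $n$ is large, $\deg f\le d$ and $\rho(f)\ge n^{-c_d+\eps}$, then $f$ is $\eps$-close to a reducible polynomial.
\end{theorem}

By \eqref{eq:KSS}, the exponent is optimal for every $d\neq3$. The case $d=2$ is Costello's conjecture.

\begin{remark}
Two quantities are not optimized. The loss for $d=3$ comes only from the count of integer points on cubics in Theorem \ref{thm:DG}. Also, the volume in Theorem \ref{thm:rank} is merely polynomial, whereas Theorem \ref{thm:NV} gives the exact order for $d=1$.
\end{remark}

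The main step in Theorem \ref{thm:inverse} is to find a small array of test vectors on which $f$ satisfies few short integer relations, and then to differentiate one of these relations. For the other two theorems we reduce the $u_l$ modulo many large primes. In Theorem \ref{thm:red} this lets us eliminate all non-linear constituents of the $u_l$, one degree at a time.

Several ingredients are adapted from other work. Section \ref{sec:sampling} develops the Fourier method of Hal\'asz \cite{Hal} and \cite{NV}. Differentiating a relation to obtain a low rank decomposition is an idea of \cite{Sch,BDE,CM}. Lemma \ref{lem:shrink} is a version of Davenport's shrinking argument \cite{Dav}, with a shifting trick as in Lovett \cite{Lov}. The refinement of a family of polynomials follows the pattern of Green and Tao \cite{GT}, and Appendix \ref{app:ring} adapts an argument of Erman, Sam and Snowden \cite{ESS}. The link with dimension growth comes from \cite{JKSW,GK}.

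\section{Conventions and a sampling lemma}\label{sec:sampling}

{\it Notation.} After an affine substitution, $x$ is uniform on $\{0,1\}^V$, where $|V|=n$. Polynomials on this cube are written multilinearly. This changes the multilinear coefficients of top degree only by a common factor. Whenever we fix some variables, we choose values that do not decrease the probability of the event under study.

The \emph{coefficient form} of a polynomial of degree at most $k$ is the symmetric $k$-linear form $T$ defined as follows. For $I\in V^k$, the value $T(e_I):=T(e_{I_1},\dots,e_{I_k})$ is the coefficient of $x_{I_1}\cdots x_{I_k}$ if $I$ is injective, and is $0$ otherwise. Fixing variables does not change $T$ on the remaining ones.

The \emph{height} of a rational number is the larger of its numerator and denominator in absolute value. The height of a vector or polynomial is the largest height of a coefficient. \emph{Polynomial height} means height $n^{O(1)}$. We write $e(t)=e^{2\pi it}$, $\psi(t)=\sin^2\pi t$, and $\|t\|$ for the distance to $\Z$. The letter $c$ denotes positive constants that may change.

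Theorems \ref{thm:rank} and \ref{thm:red} are proved along a hypothetical sequence of counterexamples with $n\to\infty$. To avoid repeated passage to subsequences, we fix a non-principal ultrafilter on the index set and read all statements modulo it. Thus a quantity is either $O(1)$ or unbounded, and either $o(1)$ or $\Omega(1)$. Sequences in $\K$ form a field $\K^*$, and $\C^*$ is algebraically closed. The rational sequences of polynomial height form a subfield $\F$. Where independence of $\eps$ matters, we track it explicitly.

\vskip2mm

{\it Poisson sums.} For a finitely supported measure $\nu$ on $\Z^V$, let $Y_\nu=\sum_y(N_y-N_y')y$, where $N_y,N'_y$ are independent Poisson variables of mean $\nu(y)/4$. For a homomorphism $\chi:\Z^V\to\R/\Z$ we have
$$\E e(\chi(Y_\nu))=\exp\Big(-\int\psi\circ\chi\,d\nu\Big).$$
For a possibly random $k$-linear form $\alpha$ with values in $\R/\Z$, put
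$$b(\nu_1,\dots,\nu_k):=\E e(\alpha(Y_{\nu_1},\dots,Y_{\nu_k})),$$
all variables being independent. Integrating out $Y_{\nu_j}$ shows that $0<b\le1$ and that decreasing $\nu_j$ cannot decrease $b$.

Let $\mu_A$ be counting measure on $\{e_i:i\in A\}$. If $\alpha$ is the coefficient form of a polynomial $P$ of degree at most $k$, and $V_1,\dots,V_k$ are disjoint, then
\begin{equation}\label{eq:decouple}
|\E e(P(x))|^{2^k}\le b(\mu_{V_1},\dots,\mu_{V_k}).
\end{equation}
Indeed, $k$ applications of Cauchy-Schwarz give this bound with $Y_{\mu_{V_j}}$ replaced by the difference of two uniform vectors in $\{0,1\}^{V_j}$. We then use $\cos^2\pi t\le e^{-\psi(t)}$ in one argument at a time.

\begin{lemma}\label{lem:jensen}
Let $\nu_1'$ be a random measure, independent of $\alpha$, with $\E\int\psi\circ\chi\,d\nu_1'\le\kappa\int\psi\circ\chi\,d\nu_1$ for all $\chi$. Put $b=b(\nu_1,\nu_2,\dots,\nu_k)$ and $b'=b(\nu_1',\nu_2,\dots,\nu_k)$. Then $\E\log^+(b/b')\le\kappa\log(1/b)$.
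\end{lemma}

\begin{proof}
We have $b=\E e^{-X}$, where $X=\int\psi(\alpha(y,Y_{\nu_2},\dots,Y_{\nu_k}))\,d\nu_1(y)$. Define $X'$ likewise from $\nu_1'$. Let $\E^*$ be expectation with the density $e^{-X}/b$. By Jensen's inequality, $\E^*X\le\log\E^*e^X=\log(1/b)$, and
$$b'\ge b\,\E^*e^{-X'}\ge b\exp(-\E^*X').$$
The mean of $\E^*X'$ over $\nu_1'$ is at most $\kappa\E^*X$.
\end{proof}

{\it Arrays.} An \emph{array} $y=(y_j^a)$ consists of $k$ \emph{slots}, the $j$th holding boundedly many vectors $y_j^1,y_j^2,\dots$. We write $T[y]$ for the tensor with entries $T(y_1^{a_1},\dots,y_k^{a_k})$.

The \emph{random array} with densities $q_1,\dots,q_k$ and constant parameter $D$ is built as follows. Partition $V$ uniformly at random into $V_1,\dots,V_k$. Keep each element of $V_j$ independently with probability $q_j$. On the kept set, give the vectors of slot $j$ independent entries uniform in $\{-D,\dots,D\}$. Their other entries are zero.

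\begin{lemma}[Sampling]\label{lem:sample}
Let $P$ be a possibly random polynomial of degree at most $k$ with coefficients in $\R/\Z$ and coefficient form $\alpha$. Suppose that $\E_P|\E_xe(P)|\ge\delta\ge n^{-O(1)}$ and $s_jq_j\le n^{-\gamma}$ for all $j$. With probability $1-O(n^{-\gamma}\log n)$, the random array satisfies
$$\E_{P,\xi}\,e\big(\alpha[y](\xi_1,\dots,\xi_k)\big)\ge e^{-k}\delta^{2^k},$$
where the entries of $\xi_j$ are independent integers with $\E e(t\xi_j^a)=e^{-s_j\psi(t)}$.
\end{lemma}

\begin{proof}
Condition on the partition and start from \eqref{eq:decouple}. For independent symmetric $X,X'$ we have $\E\psi(X+X')\le\E\psi(X)+\E\psi(X')$. Also $\psi(mt)\le m^2\psi(t)$ for $m\in\Z$. So Lemma \ref{lem:jensen} applies to $\nu_j=\mu_{V_j}$ and $\nu_j'=s_j\sum_a\delta_{y_j^a}$, with $\kappa=O(s_jq_j)$. Replace the measures one at a time, using Markov's inequality.
\end{proof}

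When $s_j\ge n^c$, the atoms of $\xi_j^a$ are $O(s_j^{-1/2})$, and $|\xi_j^a|\le\sqrt{s_j}\log n$ with probability $1-n^{-\omega(1)}$.

\section{Proof of Theorem \ref{theorem:dummy}}\label{sec:inverse}
\makeatletter\def\@currentlabel{2.1}\makeatother\label{theorem:dummy}

We first treat the terms of top degree.

\begin{proposition}\label{prop:top}
Let $k\ge1$, $\deg F\le k$ and $\P(F=0)\ge n^{-C}$. Outside a set of at most $n^\eps$ variables, the degree $k$ part of $F$ equals that of $\sum u_lv_l$. The sum has $O(1)$ terms, the $u_l$ are integer forms of positive degree and polynomial height, and $\deg u_l+\deg v_l=k$. All constants depend only on $k,C,\eps$.
\end{proposition}

\begin{proof}
Let $T$ be the coefficient form of $F$. We use integer arrays with $K$ vectors in each slot. A \emph{relation} of $y$ is a vector $z\in\Z^{[K]^k}$ with $\sum_bz_bT[y]_b=0$. Let $R_H(y)$ be the rational span of the relations of height at most $H$. Put
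$$q=n^{-\eps/(2k)},\quad M=\lfloor n^\eps/(3k)\rfloor,\quad D=K^k,\quad L=\lceil\log^2n\rceil,$$
and let $\mathbf Y$ be the random array with all densities equal to $q$.

\vskip2mm
{\it Random arrays have many relations.} Apply Lemma \ref{lem:sample} with $s_j=q^{-1/2}$ and $P=\theta\circ F$, where $\theta$ is a uniform character of the group generated by the coefficients of $F$. Consider a subarray $y$ of $\mathbf Y$ with $K_0$ vectors in each slot. With probability $1-n^{-c}$,
$$\P_\xi\big(T[y](\xi_1,\dots,\xi_k)=0\big)\gg n^{-2^kC}.$$
Some $\xi_j$ is zero with probability only $O(q^{K_0/4})$. So for $K_0=K_0(k,C,\eps)$ large, the subarray has a non-zero relation of height at most $n^k$.

By Erd\H os' theorem on complete partite hypergraphs \cite{E64}, we can choose $K$ so that every subset of $[K]^k$ of density at least $2^{-k}$ contains a product of $k$ sets of size $K_0$. Consider positions whose unit vectors form a basis modulo $R_{n^k}(\mathbf Y)$. With probability $1-n^{-c}$ they contain no such product. Hence, with this probability,
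\begin{equation}\label{eq:codim}
\operatorname{codim}R_{n^k}(\mathbf Y)<2^{-k}K^k .
\end{equation}

\vskip2mm
{\it Walks.} A \emph{move} is an array with at most $k$ non-zero entries, which belong to different variables and lie in $\{1,\dots,D\}$. A \emph{step} is a uniform choice from a list of $M$ moves, no two of which involve the same variable. The zero move may be repeated in the list. A \emph{walk} is a sum of random moves, each of which is a step conditionally on the past.

If $w$ is a step independent of $\mathbf Y$, then $\mathbf Y+w$ and $\mathbf Y$ are within $n^{-c}$ in total variation. Indeed, $\mathbf Y$ vanishes on the variables of $w$ with probability $1-O(q)$. Up to this error, $\mathbf Y+w$ is therefore $\mathbf Y$ conditioned to agree with $w$ on those variables. The density of the latter law is an average of $M$ independent variables of mean $1$ and variance $O(q^{-k})$, and $Mq^k\gg n^{\eps/2}$. By removing the steps from last to first, we get the same conclusion for walks of length $O(L)$.

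Let $w$ be such a walk. For $S\subset[k]$, let $w_S$ be the walk obtained by setting the slots outside $S$ to zero. Then
$$T[w]=\sum_{S\subset[k]}(-1)^{k-|S|}T[\mathbf Y+w_S].$$
By \eqref{eq:codim}, the $2^k$ spaces $R_{n^k}(\mathbf Y+w_S)$ have non-zero intersection with probability $1-n^{-c}$. The intersection then contains a non-zero integer vector of polynomial height. So, for some $n\le H_0\le n^{O(1)}$, every walk of length at most $K^kL$ satisfies
\begin{equation}\label{eq:walk}
\P(R_{H_0}(w)=0)\le n^{-c}.
\end{equation}

\vskip2mm
{\it An extremal array.} Let $H_{\ell+1}=H_\ell^B$, where $B=B(k,K)$ is large, and let $\delta=L^{-k-1}$. Let $\phi_\ell(y)$ be the supremum of $\P(R_{H_0}(y+w)=0)$ over walks $w$ of length $\ell L$. Take the least $\ell$ for which some array $y$ satisfies
$$\phi_\ell(y)\le\delta^{\ell+1}\qquad\text{and}\qquad\dim R_{H_\ell}(y)\le\ell .$$
By \eqref{eq:walk}, the choice $\ell=K^k$, $y=0$ qualifies. The value $\ell=0$ is impossible. Fix $y$ and put $H=H_{\ell-1}$.

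For a walk $w$ of length at most $L$, concatenation of walks gives $\E\phi_{\ell-1}(y+w)\le\phi_\ell(y)$. Markov's inequality and the minimality of $\ell$ yield
\begin{equation}\label{eq:stable}
\P\big(\dim R_H(y+w)\ge\ell\big)\ge1-\delta .
\end{equation}
Taking $w=0$, we see that $R_H(y)=R_{H^B}(y)$ and that this space has dimension $\ell$.

Choose $\mathcal B\subset[K]^k$ whose unit vectors form a basis modulo $R_H(y)$, and choose a position $a\notin\mathcal B$. The numbers $g_b=T[y]_b$, $b\in\mathcal B$, satisfy no non-zero integer relation of height at most $H^B$. Below, the exponents in $H^{O(1)}$ depend only on $k$ and $K$, and $B$ is taken much larger than all of them.

\vskip2mm
{\it Differentiating a relation.} Let $x=(x_1,\dots,x_k)$ now denote a tuple of integer vectors. Form the array $y+tx$ by adding $t_jx_j$ to $y_j^{a_j}$ for each $j$. Call $x$ \emph{good} if $\dim R_H(y+tx)\ge\ell$ for all $t\in\{0,\dots,D\}^k$. We claim that, for good $x$,
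\begin{equation}\label{eq:jet}
T[y+tx]_a\equiv\sum_{b\in\mathcal B}\Big(\sum_{S\subset[k]}c_{b,S}\prod_{j\in S}t_j\Big)T[y+tx]_b\pmod{t_1^2,\dots,t_k^2},
\end{equation}
with rational numbers $c_{b,S}=c_{b,S}(x)$ of height $H^{O(1)}$.

Let $y'$ be $y$ with $x_j$ appended to slot $j$ for each $j$. Take an integer matrix $\pi$ of height $H^{O(1)}$ with kernel $R_{D^kH}(y')$. Multilinearity expresses each entry of $T[y+tx]$ as a combination of entries of $T[y']$. Applying $\pi$ to these combinations gives the columns of a matrix $A(t)$, whose entries have degree at most one in each $t_j$.

On the grid $\{0,\dots,D\}^k$, the kernel of $A(t)$ contains $R_H(y+tx)$. So the minors of order $|\mathcal B|+1\le D$ vanish on the grid, and hence identically. The columns of $A(0)$ indexed by $\mathcal B$ are independent, since a dependence would give a relation of height $H^{O(1)}$ among the $g_b$. By Cramer's rule,
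$$\Delta(t)A_a(t)=\sum_{b\in\mathcal B}\Delta_b(t)A_b(t),$$
where $\Delta,\Delta_b$ are integer polynomials of height $H^{O(1)}$ and $\Delta(0)\ne0$. Since $T[y']$ annihilates $\ker\pi$, the entries of $T[y+tx]$ satisfy the same identity. Inverting $\Delta(t)$ modulo $t_1^2,\dots,t_k^2$ proves the claim.

Write $T(x_U,y^b)$ for the value of $T$ with $x_j$ in the slots $j\in U$ and $y_j^{b_j}$ in the others. The coefficient of $\prod_{j\in S}t_j$ in \eqref{eq:jet} reads
\begin{equation}\label{eq:system}
T(x_S,y^a)=\sum_{b\in\mathcal B}\ \sum_{U\subset S:\ b_U=a_U}c_{b,S\setminus U}\,T(x_U,y^b).
\end{equation}
The term $U=\emptyset$ is $\sum_bc_{b,S}g_b$. By induction on $S$, solutions of height $H^{O(1)}$ are therefore unique, and $c_{b,S}(x)$ depends only on $x_S$.

By \eqref{eq:stable} for a single step, there are no $M$ disjoint injective tuples $I$ for which $e_I$ fails to be good. So there is a set $J_0$ of at most $kM$ variables such that $e_I$ is good for all injective $I$ avoiding $J_0$. Let $u_{b,S}$ be the multilinear form in $x_S$ that takes the values $c_{b,S}(e_I)$ on these tuples. By multilinearity, the numbers $u_{b,S}(x)$ solve \eqref{eq:system} whenever the $x_j$ have disjoint supports avoiding $J_0$.

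\vskip2mm
{\it A common denominator.} Let $B_1$ be a large constant. We claim that, outside a set of $n^\eps$ variables, all $u_{b,S}(e_I)$ with $S\neq\emptyset$ have a common denominator at most $H^{B_1}$.

Suppose not. Choose disjoint injective tuples $I^1,I^2,\dots$ avoiding $J_0$ as follows. Let $\Delta$ be the least common denominator of the $u_{b,S}(e_I)$, $S\ne\emptyset$, over the tuples chosen so far. If $\Delta>H^{B_1}$, stop. Otherwise there are $M$ disjoint new tuples, each of which would enlarge $\Delta$, and we pick one uniformly. The process stops within $L$ rounds.

Take independent uniform $\omega_{j,s}\in\{0,1\}$. For $m\in\{0,\dots,L\}^k$ put
$$x^m_j=\sum_{s\le m_j}\omega_{j,s}e_{I^s_j},$$
where terms after the stopping time are zero. Given $\omega$, each increment $tx^m$ is a walk. By \eqref{eq:stable}, all the $x^m$ are good with probability $1-O(\delta L^k)=1-o(1)$.

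On this event $u_{b,S}(x^m)=c_{b,S}(x^m)$ for all $m$, by induction on $m$. Indeed, $u_{b,S}(x^m)=0$ if $m_j=0$ for some $j\in S$. Otherwise a mixed difference expresses $u_{b,S}(x^m)$ as a signed sum of fewer than $2^k$ earlier values and at most one $u_{b,S}(e_I)$. It thus has height $H^{O(1)}$. Uniqueness identifies it with $c_{b,S}(x^m)$, which restores the original height bound.

Consequently, with probability $1-o(1)$, the numbers $u_{b,S}(x^{(L,\dots,L)})$ have least common denominator $\Delta'\le H^{O(1)}$. Fix the tuples $I^s$ so that this holds with probability at least $1-2^{-k-1}$ over $\omega$.

A prime power dividing the final $\Delta$ divides the denominator of some $u_{b,S}(e_{I^s})$. This number is the alternating sum of $u_{b,S}(x^{(L,\dots,L)})$ over the choices of $(\omega_{j,s})_{j\in S}$. So the prime power divides $\Delta'$ with probability at least $2^{-k}$. Summing over prime powers gives $2^{-k-1}\log\Delta=O(\log H)$. This is false for large $B_1$.

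\vskip2mm
{\it Conclusion.} Take $S=[k]$ in \eqref{eq:system}. The term $U=[k]$ is absent because $a\notin\mathcal B$. Thus
$$T(e_I)=\sum_{b\in\mathcal B}\ \sum_{U\ne[k]:\ b_U=a_U}u_{b,[k]\setminus U}(e_I)\,T(e_{I_U},y^b).$$
In each product the two factors depend on complementary parts of $I$. Multiply by the monomial indexed by $I$, sum over injective $I$ outside the exceptional set, and move the common denominator into the second factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
We maintain a subcube, an identity $f-z=\sum u_lv_l$ of the required shape on it, and an event $\mathcal E\subset\{f=z\}$. Some terms are \emph{finished}, and for these $u_l=0$ on $\mathcal E$. Initially $\mathcal E=\{f=z\}$ and there is one unfinished term, $1\cdot(f-z)$.

For $k=d,\dots,0$, we remove the unfinished terms with $\deg v_l=k$, assuming that none has larger degree. Write their sum as $u\cdot v$, where $u,v$ are $s$-tuples. The vector $u$ takes $n^{O(1)}$ values. Discard from $\mathcal E$ those values which, jointly with $\mathcal E$, have probability less than $n^{-C'}$. For large $C'$ this costs at most $\rho/((d+1)n)$.

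Choose a basis $a^1,\dots,a^m$ for the span of the remaining values from among those values, and complete it to a basis of $\Q^s$ with unit vectors. Write $u=\sum u_i'a^i$, so that $u\cdot v=\sum u_i'(a^i\cdot v)$. The $u_i'$ have polynomial height and a common denominator $n^{O(1)}$, which we move into the other factors. The terms with $i>m$ are finished.

Let $i\le m$. If $k=0$, evaluating the identity at a point of $\mathcal E$ with $u=a^i$ shows that $a^i\cdot v=0$, so the term disappears. If $k\ge1$, we also pigeonhole the values of the other unfinished $u_l$. This shows that $a^i\cdot v$ plus some polynomial of degree less than $k$ vanishes with probability $n^{-O(1)}$. Apply Proposition \ref{prop:top} with $\eps/2$ and fix the exceptional variables. Then $u_i'(a^i\cdot v)$ becomes a sum of $O(1)$ terms of the required shape whose second factors have degree less than $k$.

After the stage $k=0$ every term is finished, and $O(n^{\eps/2})$ variables have been fixed.
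\end{proof}

\section{Detecting low rank}\label{sec:frames}

A function on $V^k$ has \emph{partition rank} at most $R$ if it is a sum of $R$ products $\phi(I_S)\phi'(I_{[k]\setminus S})$ with $\emptyset\ne S\ne[k]$. For $k=1$ this means that it is zero. Multiplying by monomials and summing over $I$ turns such a function into a form of Schmidt rank at most $R$.

A \emph{frame} of size $K$ is an array with $K$ vectors in each of the first $k-1$ slots and $K^{k-1}$ in the last, in which different slots have disjoint supports. For a $k$-linear form $U$ we regard $U[y]$ as a square matrix, with columns indexed by the last slot. We speak of the \emph{rank} of the frame, and call the frame \emph{singular}, according to this matrix.

Any frame can be replaced by an integer frame with $O(1)$ non-zero entries, all of size $O(1)$, without lowering the rank or enlarging the supports of the slots. To see this, view a non-zero minor as a polynomial in the entries and keep only the variables of one monomial. We call such a frame \emph{small}.

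\begin{lemma}\label{lem:border}
{\rm(a)} If $U$ agrees with a function of partition rank less than $K$ on the product of the supports of the slots of $y$, then $y$ is singular.

{\rm(b)} Let $y$ be singular. There are $\Delta\ne0$ and a function $h$ of partition rank $O_{k,K}(1)$ with the following property. If adding multiples of $e_{I_j}$ to the vectors of slot $j$, for $j\le k$, never increases the rank of $U[y]$, then $\Delta U(e_I)=h(I)$. If $U$ is integral of polynomial height and $y$ is small, then $\Delta$ and the factors in $h$ are integral of polynomial height.
\end{lemma}

\begin{proof}
For (a), each product contributes a matrix of rank at most $K^{k-2}$.

For (b), let $\Delta$ be a largest non-zero minor, with $\Delta=1$ if $U[y]=0$. Border it with a new row $(a_1,\dots,a_{k-1})$ and a new column $a_k$. After adding $t_je_{I_j}$ to $y_j^{a_j}$, the bordered minor vanishes identically in $t$. Its coefficient of $t_1\cdots t_k$ is $\pm\Delta U(e_I)$ plus $O(1)$ products, each having at least two factors that depend on disjoint non-empty parts of $I$.
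\end{proof}

Fix $1\le m\le k$. For $Z\subset W$, a frame is \emph{on} $(W,Z)$ if it is supported in $W$ and its last $m$ slots are supported in $Z$.

\begin{lemma}\label{lem:global}
Let $Z$ be a uniform $L$-subset of $W$, where $m\le L\le|W|^{1/2}$. Suppose that all frames on $(W,Z)$ are singular with probability at least $1-\delta$. Then, after deleting $O(1)$ elements of $W$, the form $U$ agrees with a function of partition rank $O_{k,K}(1)$ at every injective $I\in W^k$ whose last $m$ entries avoid a set of $O((\delta+1/L)|W|^m)$ tuples.
\end{lemma}

\begin{proof}
Order $Z$ at random, and let $Z'$ omit its last $m$ elements. The maximal rank on $(W,Z)$ is attained by a small frame. So with probability $1-O(\delta+1/L)$ it is less than $K^{k-1}$ and equals the maximal rank on $(W,Z')$. Fix $Z'$ for which the conditional probability is at least this large. Take a small frame of maximal rank on $(W,Z')$, delete its support, and apply Lemma \ref{lem:border}(b). The $m$-tuples meeting $Z'$ form a proportion $O(L/|W|)$, and we add them to the exceptional set.
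\end{proof}

Now let $k\ge2$ and $0<\gamma\le1/10$. We use two settings.
\begin{itemize}
\item[(I)] $m=k$ and $W=V$.
\item[(II)] $m=2$, and $W$ is a random subset of $V$ of density $n^{-\eta}$, where $3\gamma\le\eta\le1/4$.
\end{itemize}
In both, $Z$ is a random subset of $W$ whose density in $V$ is $n^{\gamma-1}$, with independent choices for different variables. The \emph{random frame} is the random array with $D=kK^{k-1}$ whose kept sets are $V_j\cap W$ for $j\le k-m$ and $V_j\cap Z$ for $j>k-m$.

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $P_1,\dots,P_q$ be real polynomials of degree at most $k$, with coefficient forms $\alpha_i$, such that $|\E e(P_i)|\ge n^{-A\gamma}$. Let $K>qk2^kA$. With probability $1-n^{-\gamma/2}$ over the random frame, there are non-zero $\xi_1,\dots,\xi_{k-1}\in\Z^K$ of height at most $n^\gamma$ such that, for every $i$, all entries of
$$\beta_i(\xi):=(\xi_1\otimes\dots\otimes\xi_{k-1})\,\alpha_i[y]$$
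are within $n^{-m/2+2m\gamma}$ of integers.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:sample} with $s_j=n^{1-2\gamma}$ in the last $m$ slots and $s_j=n^{2\gamma}$ in the others, and integrate out $\xi_k$. Put $N_j=\sqrt{s_j}\log n$ and $\kappa=s_k^{-1/2}\log n$. We find that the set $\mathcal A_i$ of integer points $\xi\in\prod_{j<k}[-N_j,N_j]^K$ with $\|\beta_i(\xi)\|_\infty\le\kappa$ has density at least $n^{-2^kA\gamma-o(1)}$.

Put $\Lambda=\lfloor n^{1/2-2\gamma}\rfloor$. For $0\le l<m$, let $\xi^{(l)}$ be $\xi$ with its last $l$ components multiplied by $\Lambda$. Choose independent uniform shifts $z_{i,l}$ in the doubled box. By averaging, for some shifts the set
$$\{\xi\in[0,n^\gamma]^{K(k-1)}:\ z_{i,l}+\xi^{(l)}\in\mathcal A_i\text{ for all }i,l\}$$
has density at least $n^{-qm2^kA\gamma-o(1)}$.

For $j=1,\dots,k-1$ in turn, translate each non-empty fibre of this set in the direction $\xi_j$ by minus one of its own points. This preserves cardinality. It replaces each multi-affine function $\beta_i(z_{i,l}+\xi^{(l)})$ by its part linear in $\xi_j$, and doubles the bound. We end with equally many $\xi$ of height at most $n^\gamma$ for which $\|\Lambda^l\beta_i(\xi)\|_\infty\le2^k\kappa$ for all $i$ and all $l<m$.

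Since $2^k\kappa\Lambda<1/2$, these inequalities give $\|\beta_i(\xi)\|_\infty\le2^k\kappa\Lambda^{1-m}\le n^{-m/2+2m\gamma}$. Only a proportion $O(n^{-K\gamma})$ of the box has some $\xi_j=0$.
\end{proof}

\begin{lemma}[Passing to characteristic zero]\label{lem:primes}
Let $U=(U_1,\dots,U_s)$ be integer $k$-linear forms of polynomial height. Suppose that, for unboundedly many primes $p\ge n^{1/2}$, there is $t_p\not\equiv0\pmod p$ such that the random frame is singular modulo $p$ for $t_p\cdot U$ with probability at least $1-n^{-c}$.

Then there is a non-zero $\lambda\in\Z^s$ of polynomial height such that, with probability $1-o(1)$ over $W$, the conclusion of Lemma \ref{lem:global} holds for $\lambda\cdot U$. The partition rank is $O_{k,K,s}(1)$, and there are at most $|W|^{m-c'}$ exceptional tuples, for some $c'>0$.
\end{lemma}

\begin{proof}
Expand $\det((\lambda\cdot U)[y])$, where the entries of $y$ are indeterminates indexed by $W$ in the first $k-m$ slots and by $Z$ in the rest. Let $\mathcal P(W,Z)$ be the set of coefficients of those monomials in which no element of $V$ occurs in two slots. These coefficients are integer forms in $\lambda$ of degree $K^{k-1}$ and polynomial height.

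Suppose that one of them is non-zero at $t_p$ modulo $p$. With probability $\Omega(1)$ the random partition is compatible with its monomial. By the Schwartz-Zippel lemma, the random frame is then non-singular modulo $p$ with probability at least $1/2$. Hence all of $\mathcal P(W,Z)$ vanishes at $t_p$ modulo $p$ with probability $1-O(n^{-c})$.

Take $j=\lfloor n^{c/2}\rfloor$ independent copies of $(W,Z)$, and let $\mathcal V$ be the span of their forms. The ambient space has bounded dimension. By symmetry, the forms of one more copy lie in $\mathcal V$ with probability $1-O(1/j)$. So we can fix the $j$ copies with two properties. Their forms vanish at $t_p$ modulo $p$ for half of the primes, and $\mathcal P(W,Z)\subset\mathcal V$ with probability at least $1-n^{-c/3}$.

Choose a basis $G_1,\dots,G_e$ of $\mathcal V$ among these forms. Suppose that the $G_i$ have no common non-trivial zero in the algebraic closure of $\F$. The Nullstellensatz over $\F$ then gives identities $\Delta\lambda_l^E=\sum_iQ_{l,i}G_i$ for $l\le s$, with integer polynomials $Q_{l,i}$ and a non-zero integer $\Delta$ of polynomial size. Half of our primes divide $\Delta$, which is impossible.

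So there is a common zero, and we scale one of its coordinates to $1$. Its trace to $\F$ is non-zero, and is a linear combination of at most $s$ of its conjugates, all of which are common zeros. Let $\lambda$ be the trace with denominators cleared. For each conjugate, all frames on $(W,Z)$ are singular with probability at least $1-n^{-c/3}$. Except with exponentially small probability, $Z$ contains a uniform subset of $W$ of size $\lfloor n^\gamma/2\rfloor$. Apply Markov's inequality to $W$, and then Lemma \ref{lem:global} to each of the at most $s$ conjugates.
\end{proof}

\section{Proof of Theorem \ref{thm:rank}}

We may assume that $\eps\le1$. Put $s=r+1$, and apply Theorem \ref{thm:inverse} with $C=sd/2$, fixing at most $n^{1/2}$ variables. Let $F_1,\dots,F_N$ be those $u_l$ that have degree $d$. On the remaining variables, the degree $d$ part of $f$ is that of $h_0+\sum g_lF_l$, where $g_l\in\K$ and $h_0$ is a form. The number $N$, the Schmidt rank of $h_0$ and the exponent in the heights of the $F_l$ are all $O_{d,r}(1)$.

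We claim that any $s$ of the $F_l$ have a non-trivial integer combination that differs in at most $n^{d-c}$ coefficients from a real form of Schmidt rank $O_{d,r}(1)$.

The theorem follows from the claim. The coefficient vectors of these combinations span a space that meets every coordinate subspace of dimension $r+1$ non-trivially. So this space has codimension at most $r$. Modulo it, the vector $(g_l)$ is congruent to a vector $(g_l')$ with at most $r$ non-zero entries. Take these entries as the generators of $Q$.

\vskip2mm
{\it Large level sets.} Let $F$ be an $s$-tuple of the $F_l$, with coefficient forms $U$, and let $n$ now count the remaining variables. For a prime $p\in[n^{d/2},2n^{d/2}]$,
$$\sum_{t\in(\Z/p)^s}|\E e(t\cdot F/p)|\ge p^s\,\P(F=0)\gg n^\eps .$$
Hence there is a multiple $b$ of $\eps/4$, with $0<b\le sd$, for which
$$S=\{t:|\E e(t\cdot F/p)|\ge n^{-b}\}$$
has at least $n^b$ elements. Otherwise the sum would be $O(n^{\eps/4})$. One value of $b$ serves unboundedly many primes. Put
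$$A=10d(s+1)^2,\qquad\gamma=b/A,\qquad H=2n^{2d\gamma}.$$

\vskip2mm
{\it An exact congruence.} Choose a basis $t_1,\dots,t_q\in S$ for the span of $S$. Call $\sum c_it_i$ \emph{special} if, for some integer $0<\Delta\le q!H^q$, each $\Delta c_i$ is congruent to an integer of size at most $q!H^q$. We have $q!H^q<p$, and the number of special vectors is $O(H^{q(q+1)})=o(n^b)$. So some $t_0=\sum c_it_i\in S$ is not special.

Consider the integer vectors $a\in[-H,H]^q$ for which $\sum c_ia_i$ is congruent to an integer in $[-H,H]$. If they spanned $\Q^q$, Cramer's rule would make $t_0$ special. So they are all orthogonal to one primitive integer vector $l$. Put $t_p=\sum l_it_i\not\equiv0$. For $v\in\Z^s$ we then have
\begin{equation}\label{eq:exact}
\|t_i\cdot v/p\|\le H/p\ \text{ for }0\le i\le q\quad\Longrightarrow\quad t_p\cdot v\equiv0\pmod p .
\end{equation}

\vskip2mm
{\it Conclusion.} Apply Lemma \ref{lem:shrink} in setting (I) to the polynomials $t_i\cdot F/p$, $0\le i\le q$. The size $K$ can be chosen to depend only on $d$ and $s$. By \eqref{eq:exact}, the vector $\xi_1\otimes\dots\otimes\xi_{d-1}$ is a left null vector of $(t_p\cdot U)[y]$ modulo $p$. It is non-zero modulo $p$ because $n^\gamma<p$. Lemma \ref{lem:primes} now gives the claim over $\C$. Taking real parts at most doubles the Schmidt rank. \qed

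\section{Proof of Theorem \ref{thm:red}}

A graph on $V$ is \emph{sparse} if it has at most $n^{2-c}$ edges. A form of degree $k\ge2$ is \emph{thin} if its monomials are cliques of a sparse graph. For $0<\eta\le1/4$, we say that a property holds \emph{on an $\eta$-sample} if, with probability $1-o(1)$, a random set $W\subset V$ of density $n^{-\eta}$ has a subset $W'$ of size $(1-o(1))|W|$ with that property. Thin forms stay thin on an $\eta$-sample, by Markov's inequality.

In this section $w$, $\sigma$ and $r$ denote tuples of boundedly many integer polynomials of polynomial height.

\subsection{Bias modulo primes}

\begin{lemma}\label{lem:thin}
Let $k\ge2$, let $\deg w\le k$, and let $\Gamma$ be a sparse graph. Suppose that unboundedly many primes $p\in[n^{1/2},n^{1-\eta}]$ admit $t\not\equiv0$ and a real polynomial $P$ with
$$|\E e(t\cdot w/p+P)|\ge n^{-A},$$
where $\deg P\le k$ and the monomials of degree $k$ in $P$ are cliques of $\Gamma$. Then, on an $\eta$-sample, the degree $k$ part of some $\lambda\cdot w$ is that of $\sigma_0+\sum\phi_l\phi_l'$. Here $\lambda\ne0$, the form $\sigma_0$ is thin, and the sum consists of $O(1)$ products of degree $k$ of forms of positive degree. All of these are integral of polynomial height.
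\end{lemma}

\begin{proof}
Use setting (II), with $\gamma<\eta/4$ so small that $Z$ spans no edge of $\Gamma$ with probability $1-n^{-c}$. In that case the coefficient form of $P$ vanishes on the random frame. Since $n^{-1+4\gamma}<1/p$, Lemma \ref{lem:shrink} shows that the random frame is singular modulo $p$ for $t\cdot w$ with probability $1-n^{-c}$.

Lemma \ref{lem:primes} supplies $\lambda$. Let $U$ be the coefficient form of $\lambda\cdot w$, and let $\Gamma'$ be the graph of exceptional pairs on $W$. After deleting $o(|W|)$ variables, $\Gamma'$ has maximum degree at most $|W|^{1-c}$. Since $U$ is symmetric, for each pair of positions $a\ne b$ there is $h^{ab}$ of bounded partition rank such that $U(e_I)=h^{ab}(I)$ whenever $I$ is injective and $I_aI_b\notin\Gamma'$. We must replace the $h^{ab}$ by a single function.

Call an injective tuple \emph{loose} if it is not a clique of $\Gamma'$. Call a family of loose tuples \emph{separated} if its members are disjoint and no edge joins two of them. Given such a family, let $A_j$ be its set of $j$th entries.

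Classify the members by a pair of positions that is a non-edge. This splits $A_1\times\dots\times A_k$ into at most $k^{2k}$ boxes, and each box has two sides with no edges between them. Indeed, if all sides come from the same class, take the pair defining that class. Otherwise take two sides from different classes. So $U$ has partition rank $O(1)$ on $A_1\times\dots\times A_k$, uniformly in the family.

By Lemma \ref{lem:border}(a), for a suitable new $K$ every frame with slots supported on such sets $A_j$ is singular. Choose a small frame of maximal rank over all separated families. Its family may be taken to have $O(1)$ members. Delete their variables and all neighbours of these variables.

Any remaining loose tuple $I$ can be added to the family. So Lemma \ref{lem:border}(b) gives $\Delta U(e_I)=h(I)$ for all of them. Multiply by monomials and sum over $I$. This gives the conclusion for $k!\Delta\lambda$, with $\sigma_0$ supported on cliques of $\Gamma'$.
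\end{proof}

\subsection{Approximate periods}

Let $\sigma$ be an $s$-tuple of forms of degree $k\ge1$, and let $\deg r<k$. Choose a constant $E\ge1$ such that the absolute values of all coefficients of $\sigma$ sum to at most $n^{E-1}$. For a large constant $A$, let
$$S=\{\theta\in(\R/\Z)^s:\ |\E e(\theta\cdot\sigma+P)|\ge n^{-A}\text{ for some real }P\text{ with }\deg P<k\}.$$
Define a subadditive function on $\Z^s$ by
$$\|b\|_*=\sup_{\theta\in S}\|\theta\cdot b\|+n^{-E}|b|_\infty .$$

\begin{lemma}\label{lem:kernel}
Let $A$ be large enough. Let $b$ be a random vector, independent of $x$, with $\|b\|_*\le n^{-c}$ always. For every set $\Omega$ there is $b_0\in\Z^s$ of polynomial height such that
$$\P((\sigma,r)\in\Omega)\ll\P((\sigma+b_0+b,r)\in\Omega)+n^{-2}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the law of $(\sigma,r)$ and $\mu$ the law of $(b,0)$. Fix an integer $J\ge A/c$, and let $G=\pi*(\delta_0-\mu)^{*J}$. If $\theta\notin S$ then $|\hat\pi(\theta,\cdot)|\le n^{-A}$. If $\theta\in S$ then $|1-\hat\mu(\theta,\cdot)|\le2\pi n^{-c}$. Hence $\hat G$, and therefore $G$, is $O(n^{-A})$ everywhere.

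The support of $G$ has size $n^{O(1)}$, with exponent independent of $A$. So $|G(\Omega)|\le n^{-2}$. Finally, $\pi-G$ is a bounded linear combination of the measures $\pi*\mu^{*j}$ with $1\le j\le J$.
\end{proof}

Write $\sigma_I\in\Z^s$ for the coefficient of the monomial indexed by the $k$-set $I$.

\begin{lemma}\label{lem:periods}
Suppose that $k=1$ or that the forms in $\sigma$ are thin. There are $\theta_1,\dots,\theta_m\in S$, with $m=O(\log n)$, such that
$$\|b\|_*\le\sum_j\|\theta_j\cdot b\|+O(1/n)\qquad\text{whenever }|b|_\infty\le n^{E-1}.$$
Moreover, after deleting $o(n)$ variables, $\sum_j\sum_I\|\theta_j\cdot\sigma_I\|^2=O(\log^5n)$.
\end{lemma}

\begin{proof}
Take a maximal sequence in $S$ whose subset sums are $n^{-E}$-separated. Its length is $O(\log n)$. Every element of $S$ lies within $n^{-E}$ of a combination of its terms with coefficients $0,\pm1$. This gives the first assertion.

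Fix $\theta\in S$. If $k=1$, then $\prod_i|\cos\pi\theta\cdot\sigma_i|\ge n^{-A}$ gives $\sum_i\|\theta\cdot\sigma_i\|^2=O(\log n)$.

Let $k\ge2$. Delete $o(n)$ variables so that the underlying sparse graph has degrees at most $n^{1-c}$. Partition the rest at random into $V_1,\dots,V_k$, and let $Z\subset V_1$ have density $q=\log^4n/n$. For $j\ge2$, obtain $V_j'$ from $V_j$ by removing the variables with at least two neighbours in $Z$. Let $\alpha$ be the coefficient form of $\theta\cdot\sigma$. By \eqref{eq:decouple}, Lemma \ref{lem:jensen} with $\kappa=1$, and monotonicity,
\begin{equation}\label{eq:heavy}
\E\log\big(1/b(q^{-1}\mu_Z,\mu_{V_2'},\dots,\mu_{V_k'})\big)=O(\log n).
\end{equation}
Different elements of $Z$ have disjoint neighbourhoods in the $V'_j$. So this value of $b$ is the product over $i\in Z$ of
$$\E\exp\big(-q^{-1}\psi(\alpha(e_i,Y_{\mu_{V_2'}},\dots,Y_{\mu_{V_k'}}))\big).$$

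Call $i$ \emph{heavy} if $\sum_{I\ni i}\|\theta\cdot\sigma_I\|^2\ge C_0q$, where $C_0$ is a large constant. Given $i\in Z$, each monomial containing $i$ has its other variables in $V_2',\dots,V_k'$, one in each, with probability $\Omega(1)$. So a constant proportion of the sum survives with probability $\Omega(1)$. When this happens for a heavy $i$, Lemma \ref{lem:smallball} with $\delta=\sqrt q$ shows that its factor is $1-\Omega(1)$.

By \eqref{eq:heavy}, there are $O(q^{-1}\log n)=O(n/\log^3n)$ heavy variables. Delete them for each $\theta_j$. For each $j$ the remaining sum is $O(nq)$.
\end{proof}

\begin{lemma}[Removing thin forms]\label{lem:remove}
Let the forms in $\sigma$ be thin of degree $k\ge2$, let $\deg r<k$, and let $\Omega$ be any set. On an $\eta$-sample, after fixing the other variables, there is a tuple $\sigma'$ of integer polynomials of polynomial height and degree less than $k$ such that
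$$\P((\sigma,r)\in\Omega)\ll\P((\sigma',r)\in\Omega)+n^{-2}.$$
The probability on the left is taken on the original cube.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:periods} and Markov's inequality, an $\eta$-sample $W'$ satisfies $\sum_j\sum_{I\subset W'}\|\theta_j\cdot\sigma_I\|^2\le n^{-\eta}$. With $x'$ an independent copy of $x$, put
$$\tau=\sum_{I\subset W'}\sigma_I\prod_{i\in I}(x_i-x_i').$$
Modulo $1$, each $\theta_j\cdot\tau$ equals a real polynomial of degree $k$ with $L^2$ norm at most $n^{-\eta/2}$. By hypercontractivity, each fixed $L^p$ norm is $O(n^{-\eta/2})$. So $\|\tau\|_*\le\delta:=n^{-\eta/4}$ with probability at least $1-n^{-2}$.

The sets $B_t=\{b:\|b\|_*\le t\}$ have polynomial size for $t\le1$. As in Bourgain's choice of a regular Bohr set \cite{Bou}, the pigeonhole principle gives $t=O(\delta\log n)$ with $|B_{t+\delta}|\le2|B_t|$. Let $b$ and $b'$ be uniform on $B_t$ and $B_{t+\delta}$. For every $b_0$,
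$$\P((\sigma+b_0+b,r)\in\Omega)\le2\P((\sigma-\tau+b_0+b',r)\in\Omega)+n^{-2}.$$
Combine this with Lemma \ref{lem:kernel}, and then fix $x'$, $b'$ and the variables outside $W'$. In $\sigma'=\sigma-\tau+b_0+b'$ the terms of degree $k$ cancel.
\end{proof}

\subsection{Irreducibility and integer points}

Call a multilinear form of degree $e$ \emph{negligible} if it has $o(n^e)$ non-zero coefficients. Let $\mathcal R(V)$ be the graded $\K^*$-algebra of multilinear forms of bounded degree modulo negligible ones. In products we discard monomials with a repeated variable.

For $\deg F\le e$, let $[F]_e$ be the class of the degree $e$ part of $F$. Then $[FG]_{e+e'}=[F]_e[G]_{e'}$. Deleting $o(n)$ variables does not change $\mathcal R(V)$. By Markov's inequality, any given identity in $\mathcal R(V)$ persists on an $\eta$-sample. The next lemma is proved in Appendix \ref{app:ring}.

\begin{lemma}\label{lem:ring}
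A form that is irreducible in $\mathcal R(V)$ remains irreducible on an $\eta$-sample.
\end{lemma}

Our only Diophantine input is uniform affine dimension growth.

\begin{theorem}\label{thm:DG}
Let $\Psi\in\Q[X_1,\dots,X_s]$ have degree $d\ge2$, and suppose that its degree $d$ part is irreducible over $\R$. Then $\Psi$ has $O_{s,d,\eps}(N^{s-2c_d+\eps})$ zeros in $\Z^s\cap[-N,N]^s$.
\end{theorem}

For $d\ge3$ this follows from Vermeulen's theorem \cite[Theorem 1.2]{Ver}. For an irreducible hypersurface over $\Q$ that is not cylindrical over a curve, that theorem gives $O_{s,d,\eps}(N^{s-2+\eps})$ points if $d\ge4$, and $O_{s,\eps}(N^{s-3+2/\sqrt3+\eps})$ points if $d=3$. A cylindrical $\Psi$ would be a polynomial in two linear forms, and a real binary form of degree at least $3$ is reducible. The case $d=2$ is classical (compare \cite{BHS}), and we recall its proof in Appendix \ref{app:aux}.

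\subsection{The elimination}

Suppose that Theorem \ref{thm:red} fails, with $\eps\le1$. Then $[f]_d$ is a non-zero irreducible element of $\mathcal R(V)$. Let $n_0$ be the original number of variables, and let $n=|V|$ be the current number.

We maintain a bounded tuple $u$ of \emph{generators}. These are integer polynomials of polynomial height, and each has a positive \emph{weight} that is at least its degree. We also maintain boundedly many integer polynomials $\Phi_l$ of polynomial height, with weighted degrees at most $d_l\le d$, such that:
\begin{itemize}
\item[(A)] $\P(\Phi_l(u)=0\text{ for all }l)\gg n_0^{-c_d+\eps}$;
\item[(B)] $[f]_d$ is irreducible in $\mathcal R(V)$ and lies in the ideal generated by the $[\Phi_l(u)]_{d_l}$.
\end{itemize}
Theorem \ref{thm:inverse} provides the initial data, with $\Phi_l=X_l$. We shall pass to a sample boundedly many times, using $\eta=2^{-i}\eps/10$ on the $i$th occasion. So $n\ge n_0^{1-\eps/5}$ throughout. By Lemma \ref{lem:ring}, the samples can be chosen to preserve (B).

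For $k=d,\dots,2$, we eliminate the generators of weight $k$, assuming that none has larger weight. Write $u=(w,\sigma,r)$, where $r$ has weights less than $k$, the tuple $\sigma$ consists of thin forms of degree $k$, and $w$ contains the other generators. Initially $\sigma$ is empty.

\vskip2mm
{\it Step 1: biased generators.} Consider the primes $p\in[n^{1-\eta}/2,n^{1-\eta}]$, where $\eta$ is the next unused value. Choose $A$ so that $(w\bmod p,\sigma,r)$ ranges over a box with at most $n^{A-2}$ points. Call $p$ \emph{biased} if
$$|\E e(t\cdot w/p+\theta\cdot\sigma+\theta'\cdot r)|\ge n^{-A}$$
for some $t\not\equiv0$ and some real $\theta,\theta'$.

If unboundedly many primes are biased, apply Lemma \ref{lem:thin} and pass to the sample. One member of $w$ is then a linear combination of the other members, a new thin form, products of forms of lower degree, and a polynomial of lower degree. Substitute this expression into the $\Phi_l$ and clear denominators. Add the new thin form to $\sigma$ and the new polynomials of lower degree to $r$. The lower order terms that $\sigma$ acquires when variables are fixed are also placed in $r$.

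Properties (A) and (B) are preserved, and $w$ is shorter. We repeat this until only $O(1)$ primes are biased.

\vskip2mm
{\it Step 2: equidistributed generators.} Write $\Phi_l=\sum_\alpha w^\alpha\Phi_{l,\alpha}(\sigma,r)$. Let $p$ be unbiased. By Fourier inversion, the law of $(w\bmod p,\sigma,r)$ is within $n^{-2}$ of the law in which $w\bmod p$ is uniform and independent of $(\sigma,r)$. By the Schwartz-Zippel lemma, the probability in (A) is therefore at most
$$\P\big(\Phi_{l,\alpha}(\sigma,r)\equiv0\ (\mathrm{mod}\ p)\text{ for all }l,\alpha\big)+O(1/p).$$
A non-zero integer of polynomial size is divisible by $O(1)$ of our primes. Averaging over $p$ thus replaces the congruences by equations, with total error $O(n^{-1+\eta}\log n)=o(n_0^{-1+\eps})$.

So (A) holds for the system of all $\Phi_{l,\alpha}$, with degree bounds $d_l-k|\alpha|$. The ideal in (B) can only grow, and $w$ has disappeared.

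\vskip2mm
{\it Step 3: thin generators.} Apply Lemma \ref{lem:remove}, with $\Omega$ the common zero set of the system. Replace $\sigma$ by $\sigma'$, giving it weight $k-1$. This preserves (A). It preserves (B) because $[\sigma]_k=0=[\sigma']_k$. All weights are now less than $k$.

\vskip2mm
{\it Step 4: linear generators.} After the stage $k=2$, all weights equal $1$. From here on the $\Phi_l$ may have arbitrary rational coefficients. Absorbing constants into them, we may assume that $u=\sum_ia_ix_i$ with $a_i\in\Z^s$.

If a non-trivial rational combination of the generators involves only $o(n)$ variables, fix these variables and eliminate one generator. After boundedly many such operations, any $(1-o(1))n$ of the $a_i$ span $\Q^s$.

Apply Lemma \ref{lem:periods} with $k=1$ and $\sigma=u$. All but $o(n)$ of the $a_i$ satisfy $\|a_i\|_*\le n^{-1/2+\eps/20}$. Choose a basis $a_{i_1},\dots,a_{i_s}$ among them. Put $N=n^{1/2-\eps/10}\ge n_0^{1/2-\eps/4}$, and apply Lemma \ref{lem:kernel} to $b=\sum m_ja_{i_j}$, with $m$ uniform in $\Z^s\cap[-N,N]^s$. For some $b_0$, the polynomials $\Phi_l(b_0+\sum m_ja_{i_j})$ have
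$$\gg n_0^{-c_d+\eps}N^s\ge N^{s-2c_d+\eps}$$
common zeros $m$ in this box.

By (B), these polynomials are not all zero. Components of codimension at least two contribute $O(N^{s-2})$ points. So the polynomials have a common factor $\Psi$, irreducible over $\Q$ and of degree $1\le e\le d$, with $\gg N^{s-2c_d+\eps}$ zeros in the box.

Let $G$ be the degree $e$ part of $\Psi$, written in the original coordinates. Then $G([u]_1)$ divides every $[\Phi_l(u)]_{d_l}$, and hence divides $[f]_d$. Since $[f]_d$ is irreducible, $e=d$ and $G$ is irreducible over $\K$. In particular $G$ is irreducible over $\R$. This contradicts Theorem \ref{thm:DG}, applied with $\eps/2$. \qed

\appendix

\section{Proof of Lemma \ref{lem:ring}}\label{app:ring}

Write $\mathcal R=\mathcal R(V)$, and let $\mathcal R_+$ be the ideal of elements of positive degree. Choose homogeneous elements that lift a basis of $\mathcal R_+/\mathcal R_+^2$. They generate $\mathcal R$.

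\vskip2mm
{\it These elements are algebraically independent.} We follow \cite[Section 2]{ESS}. Let $F(\zeta_1,\dots,\zeta_m)=0$ be a non-zero weighted homogeneous relation of least degree, in which $\zeta_m$ occurs and has the largest degree. Write $F=\sum_{j\le q}a_jX_m^j$ with $a_q\ne0$. Put $G=a_q$ if $a_q$ is non-constant, and $G=qa_qX_m+a_{q-1}$ otherwise. Then $G(\zeta)\ne0$. This follows from minimality in the first case, and from independence modulo $\mathcal R_+^2$ in the second.

Fix representatives of the $\zeta_j$. The derivative $\partial_i$ of a negligible form is negligible for all but $o(n)$ variables $i$. The derivative of a non-negligible form of positive degree is non-negligible for $\Omega(n)$ variables. So we can choose $i$ with $\partial_iF(\zeta)=0$ and $\partial_iG(\zeta)\ne0$ in $\mathcal R$. The chain rule holds up to monomials containing $x_i$, which are negligible.

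Express each $\partial_i\zeta_j$ as a polynomial $G_j$ in the generators. For degree reasons, $G_j$ does not involve $X_m$. Let $\partial$ be the formal derivation $X_j\mapsto G_j$. Then $\partial F$ is a relation of smaller degree, so it is the zero polynomial. Its coefficients of $X_m^q$ and $X_m^{q-1}$ give $\partial a_q=0$ and $qa_qG_m+\partial a_{q-1}=0$. In both cases $\partial G=0$, a contradiction.

Thus $\mathcal R$ is a polynomial ring, and so is $\mathcal R(W)$. An irreducible form is an irreducible polynomial in finitely many generators. It therefore suffices to show that, on a sample, these generators stay linearly independent modulo $\mathcal R(W)_+^2$.

\vskip2mm
{\it Independence survives sampling.} Let $\zeta$ be the tuple of those generators that have a given degree $k$, and fix $K$. Call $Z\subset V$ a \emph{witness} if, for every non-zero vector $\lambda$ over $\K$, some frame of size $K$ supported in $Z$ is non-singular for $\lambda\cdot\zeta$. We claim that, for some constant $L(K)$, witnesses have density $\Omega(1)$ among the sets of size $L(K)$.

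Otherwise there is an unbounded $L\le n^{1/4}$ for which witnesses have density $o(1)$ among the sets of size $L^2$. Take $L$ independent uniform $L$-sets. With probability $1-o(1)$, some $\lambda\neq0$ makes all frames on each of them singular. The determinants of these frames are forms in $\lambda$, lying in a space of bounded dimension. As in Lemma \ref{lem:primes}, their span contains the determinants coming from one more $L$-set with probability $1-O(1/L)$.

Hence there is a fixed $\lambda\ne0$ for which all frames on a random $L$-set are singular with probability $1-o(1)$. Lemma \ref{lem:global} with $m=k$ gives $\lambda\cdot\zeta\in\mathcal R_+^2$. This contradiction proves the claim.

For each fixed $K$, Chebyshev's inequality shows that, with probability $1-o(1)$, the density of witnesses of size $L(K)$ in $W$ is at least half of their density in $V$. By a diagonal argument this holds, with probability $1-o(1)$, simultaneously for all $K$ up to an unbounded limit.

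Suppose that $\lambda\cdot\zeta\in\mathcal R(W)_+^2$ for such a $W$ and some $\lambda\ne0$. Its coefficient form then agrees with a function of bounded partition rank $R$ at all but $o(|W|^k)$ injective tuples. Take $K>R$. Some witness of size $L(K)$ in $W$ contains no exceptional tuple, contrary to Lemma \ref{lem:border}(a). \qed

\section{Two auxiliary estimates}\label{app:aux}

\begin{lemma}\label{lem:smallball}
For each $l\ge1$ there is $\kappa_l>0$ with the following property. Let $\beta$ be an $l$-linear form on $\Z^{V_1}\times\dots\times\Z^{V_l}$ with values in $\R/\Z$, and let $Y=(Y_{\mu_{V_1}},\dots,Y_{\mu_{V_l}})$. If $\delta\le\kappa_l$ and $\P(\|\beta(Y)\|>\delta)\le\kappa_l$, then
$$H(\beta)^2:=\sum_I\|\beta(e_I)\|^2=O_l(\delta^2).$$
\end{lemma}

\begin{proof}
Lift the coefficients to $[-1/2,1/2]$. The resulting real variable has $L^2$ and $L^4$ norms comparable to $H(\beta)$. So the Paley-Zygmund and Chebyshev inequalities give
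\begin{equation}\label{eq:PZ}
\P\big(\|\beta(Y)\|\ge cH(\beta)\big)\ge c\qquad\text{whenever }H(\beta)\le c,
\end{equation}
with $c=c(l)$.

For $l=1$ we have $\exp(-\sum_i\psi(\beta(e_i)))=\E\cos2\pi\beta(Y)\ge1-O(\kappa_1)$. So $H(\beta)$ is small, and \eqref{eq:PZ} gives $H(\beta)=O(\delta)$.

For $l>1$, let $Y'$ consist of the last $l-1$ arguments. By Markov's inequality and the case $l=1$, there is an event $\mathcal G$ of probability at least $1-\sqrt{\kappa_l}$ on which $\sum_i\|\beta(e_i,Y')\|^2=O(\delta^2)$. By induction, $H(\beta(e_i,\cdot))=O(\delta)$ for each $i$. If $\kappa_l$ is small, \eqref{eq:PZ} now gives
$$\E\big(\|\beta(e_i,Y')\|^21_{\mathcal G}\big)\gg H(\beta(e_i,\cdot))^2.$$
Sum this over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DG} for $d=2$]
The quadratic part either has rank at least $3$, or is semidefinite of rank $2$. After an invertible linear change of coordinates with bounded integer coefficients, its restriction to the first two variables is non-degenerate. Fixing the other variables gives a conic.

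Such a conic has $O(N^\eps)$ integer points of height $O(N)$, unless it is a pair of rational lines. Indeed, a pair of conjugate lines has at most one rational point. An irreducible conic with five points in the box is determined by them, so it has an integer equation of height $N^{O(1)}$. Completing squares gives $X^2-aY^2=b$ with $ab\ne0$, and the divisor bound in quadratic fields applies.

In the semidefinite case, rational lines do not occur. If the rank is at least $3$, the discriminant of the conic is a non-zero polynomial in the other $s-2$ variables. So rational lines occur in $O(N^{s-3})$ fibres, and each of these has $O(N)$ points.
\end{proof}

\end{document}
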